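\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lis}{\mathsf{lis}}
\newcommand{\best}{\mathsf{best}}
\newcommand{\eval}{\mathsf{eval}}

\begin{document}

\title{Maintaining Longest Increasing Subsequences and Greene Invariants over Sliding Windows in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Longest increasing subsequences in sliding windows were studied by Albert et al.~\cite{albert} in 2004. A new letter can be appended in logarithmic time, but the known exact online algorithms need time polynomial in the window size $n$ to delete the oldest letter, even if only the length of the subsequence is wanted. Our main result is a deterministic algorithm with polylogarithmic worst-case update time, which also allows insertions and deletions at \emph{both} ends of the sequence. We then consider unions of several increasing subsequences, whose maximum sizes are the Greene invariants. We maintain the first $k$ of them over a sliding window, together with the first $k$ rows of the Robinson--Schensted tableau, in $O(k^5\log^5 n)$ worst-case time per update. As a step toward this, we show that they can be queried for any substring of a static sequence after $O(k^5n\log^4n)$ preprocessing time. This extends Tiskin's range structure from $k=1$ to every $k$.
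\end{abstract}

\section{Introduction}

Finding a longest increasing subsequence (LIS) is one of the basic computations on sequences, and its length is a standard measure of sortedness and trend. Patience sorting computes the length in $O(n\log n)$ time~\cite{fredman} and absorbs a newly appended letter in $O(\log n)$ time. For a time series, however, one usually looks at a \emph{window} of recent data, so that old letters must also leave. Albert et al.~\cite{albert} process all windows of a sequence of length $N$ in $O(N\log\log N+\mathrm{OUT})$ time, where $\mathrm{OUT}$ is the total LIS length over all windows. Chen et al.~\cite{chen} remove the first term, and Li et al.~\cite{li} give a structure that deletes from a window of $n$ letters in $O(n)$ time. Such bounds are natural when a subsequence is printed at every step. If only the length $\lambda$ is wanted, they still allow time of order $\lambda$ per step, and $\lambda$ is about $2\sqrt n$ for a random window and can be as large as $n$.

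Later work avoids this dependence on $\lambda$, each time at some price. Tiskin~\cite{tiskin} finds the LIS length of any substring after near-linear preprocessing, but the sequence must be known in advance. The richer range structures in~\cite{ggk,kr,dgdg} are static as well. Gawrychowski and Janczewski~\cite{gjapprox} support arbitrary updates in polylogarithmic time, but only approximate the length. Kociumaka and Seddighin~\cite{ks} support arbitrary updates exactly, in randomized time $\tilde O(n^{2/3})$. For arbitrary updates with substring queries, polynomial time is necessary under the online matrix--vector conjecture~\cite{gjlower}. To our knowledge, it has remained open whether the exact LIS length of a sliding window can be maintained online in polylogarithmic time. In this paper we show that it can, in $O(\log^5n)$ deterministic worst-case time. With $O(\log^7n)$ time per update, letters may be inserted and deleted at both ends, and an LIS can be reported on demand.

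The LIS length is the first of the \emph{Greene invariants} $G_1,G_2,\ldots$, where $G_t$ is the largest size of a union of $t$ increasing subsequences. Their differences are the row lengths of the Robinson--Schensted tableau~\cite{greene}. Static algorithms for them are given in~\cite{fw,tiskinrsk}, but we know of no near-linear range structure and no sublinear-time window algorithm even for $G_2$. We provide both for every fixed number $k$ of rows.

To see the difficulty, suppose that we cut the window into $O(\log n)$ blocks of geometrically growing sizes. For each block, Tiskin's structure represents the matrix of LIS lengths over all intervals of values. Concatenating blocks corresponds to the $(\max,+)$-product of these matrices. A single entry of the product is a maximum over many values, and forming the whole product takes time at least linear in the \emph{larger} block. So the small blocks near the ends cannot be combined cheaply with the large ones in the middle. For $k\ge2$ there is a further obstacle: the $k$ subsequences pass from one block to the next at $k$ different values, and the matrix product formula is lost altogether.

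We overcome these obstacles with two ideas. First, for a single subsequence, we never form the product. A small block placed next to a large word stores thresholds that locate the best crossing value without touching the large word. Further thresholds decide whether the block should be used at all, which keeps the recursion into the large word from branching (Section~\ref{sec:deque}). Second, for $k$ subsequences, we replace each of two concatenated words by $k$ rows of a tableau. An interval of values is then described by $O(k^2)$ numbers. As the two words change, the increments of these numbers are monotone, so their entire history can be found by binary search and stored compactly (Sections~\ref{sec:range} and~\ref{sec:window}).

Several ingredients come from earlier work. A binary tree over the middle index of a Monge product underlies Tiskin's multiplication algorithm~\cite{tiskin} and the witness structure of~\cite{ggk}, and Russo~\cite{russo} recovers a sparse Monge matrix by binary search. Locating a best crossing point and then recursing is the principle of Voronoi-based distance oracles such as~\cite{cgmw}. Our scheduling is a form of the logarithmic method~\cite{bs,ovl} and, for windows, exploits the known order of deletions as in~\cite{ds}.

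\section{Preliminaries}

A \emph{word} is a finite sequence of distinct \emph{letters} from a totally ordered set. We work on a word RAM and compare two letters in constant time. Repeated values cause no trouble: a value $a$ at index $i$ is replaced by the pair $(a,-i)$, ordered lexicographically. Let $G_t(w)$ be the largest number of letters of $w$ covered by $t$ increasing subsequences. Two symmetries preserve $G_t$. The \emph{mirror} $w^*$ is $w$ read backward with the order of letters reversed. The \emph{transpose} of $w$ lists the positions of its letters in order of increasing value.

A \emph{cut} is one of $\pm\infty$, or a symbol $a^-$ or $a^+$ lying immediately below or above a letter $a$. For an interval $I=(x,y)$ between two cuts, $w|_I$ is the subsequence of the letters in $I$. We put $\lis_w(x,y)=G_1(w|_{(x,y)})$. The following is a known result on substrings, applied to the transpose.

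\begin{fact}[\cite{tiskin,ggk}]\label{fact:range}
A word $B$ of length $s$ can be preprocessed in $O(s\log^2s)$ time so that $\lambda=\lis_B(x,y)$ is returned in $O(\log s)$ time, and a subsequence attaining it in $O((1+\lambda)\log s)$ time.
\end{fact}

We also use persistent balanced search trees~\cite{dsst} and \emph{dominance counting}: after $O(m\log m)$ preprocessing of $m$ points, the number of points in a quadrant is found in $O(\log m)$ time~\cite{chazelle}.

Let $P(w)$ be the tableau obtained by row-inserting the letters of $w$, and let $R_1,R_2,\ldots$ be its rows from the top, possibly empty. The \emph{row word} of a (skew) tableau reads its rows from the bottom to the top. We write $u\equiv v$ (Knuth equivalence) if $P(u)=P(v)$. Define the \emph{stacks}
\[
\Gamma_c(w)=R_c\cdots R_2R_1,\qquad \Sigma_c(w)=\Gamma_c(w^*)^*=S_1S_2\cdots S_c .
\]
Each $R_t$ and $S_t$ is an increasing word, and we call both kinds \emph{rows}. We need three standard facts~\cite[Chapters 1--3]{fulton}. They also hold with repeated letters and weakly increasing subsequences.
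\begin{description}
\item[(T1)] $G_c(w)$ is the number of letters in $\Gamma_c(w)$~\cite{greene}.
\item[(T2)] A word $w$ is equivalent to the row word of $P(w)$. Equivalence is preserved by concatenation, by mirroring, and by restriction to an interval of values. Erasing the letters above a cut $y$ from $P(w)$ gives $P(w|_{(-\infty,y)})$.
\item[(T3)] Jeu de taquin turns a skew tableau with row word $w$ into $P(w)$. Each elementary move either shifts a letter within its row, or lifts one letter to the row above. In the latter case, the word formed by the two rows is replaced by an equivalent one. Rows stay increasing throughout.
\end{description}

The first $k$ rows of $P(uv)$ are obtained by inserting $v$ into the first $k$ rows of $P(u)$. Hence $G_t(uv)=G_t(\Gamma_k(u)v)$ for $t\le k$. By mirroring, $v$ may likewise be replaced by $\Sigma_k(v)$. Together with (T2), this gives for $t\le k$ and $I=(x,y)$:
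\begin{equation}\label{eq:stacks}
G_t\big((uv)|_I\big)=G_t\Big(\big(\Gamma_k(u|_{(x,\infty)})\,\Sigma_k(v|_{(-\infty,y)})\big)\big|_I\Big).
\end{equation}

\subsection{Update operations}

We maintain a word $W$ that is initially empty and never has more than $n$ letters, where $n$ is known. The word after $\tau$ updates is $W(\tau)$. Updates arrive online, and we consider two settings.

\medskip\noindent
\emph{Updates at both ends} insert or delete a letter at the left or right end of $W$.

\medskip\noindent
\emph{Sliding window updates} append a letter on the right or delete the leftmost letter. They may be interleaved arbitrarily, so the window need not have a fixed size.

\medskip
We keep $W$ in a persistent tree ordered by position, so that earlier versions can be read in $O(\log n)$ time per letter. Throughout, $1\le k\le n$.

\section{Common tools and the easier update}

This section collects an inequality, a compact description of stacks, and a schedule for background computations. It then handles the one easy operation, appending a letter.

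\subsection{An exchange inequality}

The next proof splits a sorted list into its odd and even members, a device familiar from Schur positivity; see, e.g.,~\cite{lpp}.

\begin{proposition}\label{prop:exchange}
Let $\alpha\gamma\beta$ be a word in which $\alpha$ and $\beta$ are increasing. Let $\alpha'$ be $\alpha$ without one letter $a$, and let $\beta'$ be $\beta$ without one letter $b$. Then
\[
G_t(\alpha\gamma\beta)+G_t(\alpha'\gamma\beta')\le G_t(\alpha\gamma\beta')+G_t(\alpha'\gamma\beta).
\]
\end{proposition}
\begin{proof}
Split $\alpha\gamma\beta$ into increasing pieces numbered $1,\ldots,N$, the first being $\alpha$ and the last being $\beta$. Let $\pi(e)$ be the number of the piece containing the letter $e$. A \emph{track} is a nondecreasing function $f$ from the letters, ordered by value, to $\{1,\ldots,N\}$. It \emph{hits} $e$ if $f(e)=\pi(e)$. The letters hit by a track form an increasing subsequence, and every increasing subsequence is hit by some track. So $G_t$ of any of the four words is the largest number of its letters hit by $t$ tracks.

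Take $t$ optimal tracks for each word on the left side. Sort their $2t$ values at each letter, obtaining tracks $f_1\le\cdots\le f_{2t}$. Use the odd ones for $\alpha\gamma\beta'$ and the even ones for $\alpha'\gamma\beta$. If a letter $e\notin\{a,b\}$ is counted twice on the left, then $\pi(e)$ occurs in two consecutive places of the sorted list, so $e$ is counted twice on the right. If it is counted once on the left, it is counted at least once on the right. The letters $a$ and $b$ are counted at most once on the left. If $a$ is counted, then $f_1$ hits it because $\pi(a)=1$. If $b$ is counted, then $f_{2t}$ hits it because $\pi(b)=N$.
\end{proof}

As a consequence, for cuts $x\le x'\le y\le y'$ we have the Monge inequality
\begin{equation}\label{eq:monge}
G_t(w|_{(x,y')})+G_t(w|_{(x',y)})\le G_t(w|_{(x,y)})+G_t(w|_{(x',y')}).
\end{equation}
Indeed, by telescoping we may assume that $(x,x')$ and $(y,y')$ contain one letter of $w$ each. These become the first and last letters in the transpose of $w|_{(x,y')}$, and Proposition~\ref{prop:exchange} applies.

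\subsection{Summaries}

\begin{definition}
Let $\rho_1,\ldots,\rho_{2k}$ be increasing words with no common letters. The \emph{summary} of an interval $I$ is the array
\[
g_{t,c}=G_t\big((\rho_1\cdots\rho_c)|_I\big),\qquad 1\le t,c\le 2k .
\]
\end{definition}

\begin{proposition}\label{prop:merge}
The summary of the union of two adjacent intervals can be computed from their summaries in $O(k^3)$ time.
\end{proposition}
\begin{proof}
List the letters in $I$ by increasing value and replace each letter of $\rho_c$ by $c$. This gives a sequence $\omega(I)$ over $\{1,\ldots,2k\}$, and $\omega(I\cup I')=\omega(I)\omega(I')$ when $I'$ follows $I$. Increasing subsequences of $(\rho_1\cdots\rho_c)|_I$ correspond to weakly increasing subsequences of $\omega(I)$ with entries at most $c$. By (T1) and (T2), $g_{t,c}$ is the number of entries at most $c$ in the first $t$ rows of $P(\omega(I))$. So the summary determines the multiplicities in each row of this tableau, and conversely.

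It remains to insert the at most $2k$ rows of $P(\omega(I'))$, bottom row first, into $P(\omega(I))$. We use the piecewise-linear form of row insertion; see~\cite{ny}. Suppose that a weakly increasing sequence with $\mu_c$ copies of $c$ is inserted into a row having $\eta_c$ entries at most $c$. By (T1), the new row has $\eta'_c=\max(\eta_c,\eta'_{c-1})+\mu_c$ entries at most $c$, where $\eta'_0=0$. The bumped sequence is weakly increasing, and its multiplicities follow by subtraction. Each of the $O(k^2)$ pairs of rows thus takes $O(k)$ time.
\end{proof}

\subsection{Scheduling}\label{sec:schedule}

Let $L=\lceil\log_2n\rceil$. For each \emph{level} $\ell=0,\ldots,L$ and each multiple $\tau$ of $s=2^\ell$, we launch at time $\tau$ a \emph{job} $(\ell,\tau)$ that computes some information about $W(\tau)$. A job of level $0$ is executed at once. The work of any other job is spread evenly over the next $s$ updates. In each update, running jobs are advanced before new ones are launched.

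Let $\tau'$ be the largest multiple of $2s$ with $\tau'\le\tau-2s$. If $\ell<L$ and $\tau'\ge0$, the job $(\ell+1,\tau')$ is the \emph{parent} of $(\ell,\tau)$. The parent has finished by time $\tau$, and
\[
\tau-\tau'<4s .
\]
For a job without a parent we have $|W(\tau)|\le2s$. If every job of level $\ell$ takes $O(2^\ell T)$ time, then the jobs cost $O(T\log n)$ per update in the worst case.

\subsection{Appending a letter}\label{sec:append}

The \emph{row tree} of a word $w$ is a persistent search tree on the letters of $\Gamma_k(w)$, each labelled with its row. Every node stores the number of letters of each row in its subtree. It also stores the summary of the subtree for $\rho_1\cdots\rho_k=R_k\cdots R_1$, with $\rho_{k+1},\ldots,\rho_{2k}$ empty. By Proposition~\ref{prop:merge}, we can insert, delete or relabel a letter, or find the summary of an interval, in $O(k^3\log n)$ time. Appending a letter to $w$ is a row insertion, which makes at most $k$ successor searches and $O(k)$ such changes. It therefore takes $O(k^4\log n)$ time.

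\section{Updates at both ends}\label{sec:deque}

In this section we maintain $\lis_W$ under updates at both ends. We represent a word by \emph{layers}: $W_0$ is empty, and for $q=1,\ldots,h$ either $W_q=B_qW_{q-1}$ (a \emph{left} layer) or $W_q=W_{q-1}B_q$ (a \emph{right} layer). We always have $h=O(\log n)$. Only left layers are described. Right layers are their mirror images, with the roles of the lower cut $x$ and the upper cut $y$ exchanged.

\paragraph{Crossing values.}
Fix a left layer $q$, and write $B=B_q$ and $M=W_{q-1}$. Its \emph{sites} are the cuts $a^+$ with $a\in B$. A site $z$ is \emph{feasible} for $(x,y)$ if $x<z\le y$. Put
\[
\phi_{x,y}(z)=\lis_B(x,z)+\lis_M(z,y)
\]
for feasible $z$, and $\phi_{x,y}(z)=-\infty$ otherwise. An increasing subsequence of $BM$ either avoids $B$ or has a last letter in $B$. Therefore
\begin{equation}\label{eq:layer}
\lis_{W_q}(x,y)=\max\Big\{\lis_M(x,y),\ \max_z\phi_{x,y}(z)\Big\}.
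\end{equation}

\begin{proposition}\label{prop:threshold}
Fix $x$, and let $Z,Z'$ be sets of sites with all of $Z$ below all of $Z'$. Consider the following statements about $y$:
\[
\textup{(S1)}\ \ \max_{z\in Z'}\phi_{x,y}(z)>\max_{z\in Z}\phi_{x,y}(z),
\qquad\quad
\textup{(S2)}\ \ \max_{z}\phi_{x,y}(z)>\lis_M(x,y).
\]
Each of them either never holds, or holds exactly for the cuts $y$ above some letter of $W_q$.
\end{proposition}
\begin{proof}
Suppose that the statement holds at $y$, and let $z'$ attain its left side. Then $x<z'\le y$. A finite term on the right side has the form $\lis_B(x,z)+\lis_M(z,y)$ with $x\le z<z'$, where $z=x$ in (S2). No further term on the right becomes finite when $y$ grows. By~\eqref{eq:monge}, $\lis_M(z',y)-\lis_M(z,y)$ does not decrease when $y$ grows. So the statement stays true. Finally, it depends on $y$ only through the set of letters of $W_q$ below $y$, and it is false when this set is empty.
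\end{proof}

We call this letter, or $\infty$ if there is none, the \emph{threshold} of the statement. A binary search over the letters of $W_q$ finds it with $O(\log n)$ tests.

\paragraph{Finding the best site.}
Build a balanced binary tree over the sites. We would like to store the threshold of (S1) for the two children of each node and for every $x$. This is affordable because a small node distinguishes only a few values of $x$.

For $a\in B$ and $x<a$, let $\delta_a(x)=\lis_B(x,a^+)-\lis_B(x,a^-)\in\{0,1\}$. By~\eqref{eq:monge}, $\delta_a$ is nondecreasing. So it changes at most once, when $x$ passes a letter $\sigma(a)$ of $B$. For a node $\nu$ with $|\nu|$ sites, the letters $a$ and $\sigma(a)$ with $a^+\in\nu$ divide all cuts into at most $2|\nu|+1$ \emph{classes}.

Let $x$ and $x'$ be in the same class. The same sites of $\nu$ lie above both. From one such site to the next site $a^+$, the values $\lis_B(x,\cdot)$ and $\lis_B(x',\cdot)$ grow by the same amount $\delta_a(x)=\delta_a(x')$. Hence $\phi_{x,y}$ and $\phi_{x',y}$ differ on $\nu$ by a constant, and (S1) for the children of $\nu$ has the same threshold for $x$ and $x'$. We store one threshold per class.

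Given $x$ and $y$, we now descend from the root, going right exactly when (S1) holds. Each step needs one binary search for the class of $x$. In $O(\log^2n)$ time, and without accessing $M$, we reach a site $\best(q,x,y)$ that maximizes $\phi_{x,y}$.

\paragraph{Evaluation.}
Equation~\eqref{eq:layer} still calls for two evaluations in $M$, which would give $2^h$ calls in total. To prevent this, every site $z$ of a left layer $q$ carries a \emph{table}. For each left layer $p<q$, the table gives the threshold of (S2) in layer $p$ for $x=z$. Sites of right layers carry the mirrored tables.

The procedure $\eval(q,x,y)$ returns $\lis_{W_q}(x,y)$ for $x\le y$. It returns $0$ for $q=0$. For a left layer it does the following:
\begin{enumerate}
\item Compute $z=\best(q,x,y)$. If $z$ is not feasible, return $\eval(q-1,x,y)$.
\item Otherwise the answer is the larger of $\eval(q-1,x,y)$ and $\lis_B(x,z)+\eval(q-1,z,y)$. If $x$ carries a table, look up which one is larger and make only that call. If not, make both calls.
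\end{enumerate}

\begin{proposition}\label{prop:eval}
If $u\in\{0,1,2\}$ of the two cuts carry no table, then $\eval(q,x,y)$ takes $O(\log^{u+3}n)$ time.
\end{proposition}
\begin{proof}
Let $T_u(q)$ bound the number of calls. The recursion branches only at a cut without a table, and in one of the two branches this cut is replaced by a site, which has one. So $T_0(q)\le q+1$ and $T_u(q)\le1+T_u(q-1)+T_{u-1}(q-1)$. This gives $T_u(h)=O(h^{u+1})$. Each call spends $O(\log^2n)$ time outside of the recursion.
\end{proof}

The following is proved in Section~\ref{sec:build}.

\begin{proposition}\label{prop:build}
A layer of $s$ letters can be added in $O(s\log^6n)$ time without modifying the existing layers.
\end{proposition}

\paragraph{Algorithm.}
We use the schedule of Section~\ref{sec:schedule}. For $s=2^\ell$, the \emph{core} $C(\ell,\tau)$ is $W(\tau)$ with $4s$ letters removed from each end; it is empty if $|W(\tau)|\le8s$. The job $(\ell,\tau)$ builds a layered representation of this core. There are two cases:
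\begin{itemize}
\item The job has a parent with a nonempty core $C'$. At time $\tau'$, there were $8s$ letters on each side of $C'$. Fewer than $4s$ updates have happened since, so $C'$ is intact and has between $4s$ and $12s$ letters on each side. Hence $C(\ell,\tau)=BC'B'$ with $|B|,|B'|\le8s$. We add two layers to the parent's representation, skipping empty ones.
\item Otherwise $|W(\tau)|\le20s$, and we represent the core by a single layer.
\end{itemize}
After the job $(0,\tau)$, at most two more layers of constant size give a representation of $W(\tau)$. It has at most $2L+4$ layers. Each job takes $O(s\log^6n)$ time by Proposition~\ref{prop:build}.

A query is one call of $\eval$. To report a subsequence, follow the chain of calls that attains the maximum. Each step that selects a site specifies an interval of values in one block, and we report an LIS of that part by Fact~\ref{fact:range}. These pieces together form an LIS of the queried word. We have shown:

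\begin{theorem}\label{thm:deque}
A word $W$ of at most $n$ letters can be maintained under updates at both ends in $O(\log^7n)$ deterministic worst-case time per update. For any interval $I$ of values, the LIS length $\lambda$ of $W|_I$ is returned in $O(\log^5n)$ time, and an LIS in $O(\log^5n+\lambda\log n)$ time.
\end{theorem}

\subsection{Details of adding a layer}\label{sec:build}

We add a left layer $q$ with block $B$, $|B|=s$, in three steps.

\paragraph{Step I: Preprocessing.}
Apply Fact~\ref{fact:range} to $B$, find each $\sigma(a)$ by binary search, and sort the class boundaries of each node. Obtain a search tree on the letters of $W_q$ by inserting $B$ persistently into the tree for $W_{q-1}$. All this takes $O(s\log^2n)$ time.

\paragraph{Step II: Tables.}
For each site $z$ of the new layer, go through the left layers $p<q$ in increasing order. To test (S2) in layer $p$ at a cut $y$, compute $z'=\best(p,z,y)$. If $z'$ is not feasible, the statement is false. Otherwise compare
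\[
\lis_{B_p}(z,z')+\eval(p-1,z',y)\qquad\text{with}\qquad \eval(p-1,z,y).
\]
The site $z'$ has a table, and the table of $z$ is already complete for the layers below $p$. By Proposition~\ref{prop:eval}, a test takes $O(\log^4n)$ time. There are $O(s\log n)$ thresholds, each needing $O(\log n)$ tests, for a total of $O(s\log^6n)$.

\paragraph{Step III: Nodes.}
Process the nodes from the leaves upward, and choose one cut $x$ from each class. To test (S1) at a cut $y$, descend in the two children to find their best sites. Evaluate $\phi_{x,y}$ at each of these sites $z$, calling $\eval(q-1,z,y)$ if $z$ is feasible. Since $z$ has a table by Step II, a test takes $O(\log^4n)$ time. The nodes have $O(s\log n)$ classes in total, so this step also takes $O(s\log^6n)$ time. This proves Proposition~\ref{prop:build}.

\section{Range queries for $k$ rows}\label{sec:range}

We now turn to $G_1,\ldots,G_k$, beginning with static words. By Equation~\eqref{eq:stacks}, a query on a concatenation involves one stack from each factor. We first determine how these stacks change with the query.

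\paragraph{Change of the stacks.}
\begin{definition}
A word $u'$ is a \emph{left extension} of $u$ if $u'\equiv\alpha\gamma$ and $u\equiv\alpha'\gamma$, where $\alpha$ is increasing and $\alpha'$ is $\alpha$ without one letter. A \emph{right extension} is the mirrored notion.
\end{definition}

\begin{proposition}\label{prop:slide}
Let $u'$ arise from $u$ by prepending a letter or by deleting the smallest letter, and let $c\ge1$. Apart from the deleted letter, all letters of $\Gamma_c(u)$ lie in $\Gamma_c(u')$, and at most one further letter \emph{enters} $\Gamma_c(u')$. Let $I$ be an interval not containing the deleted letter. If a letter of $I$ enters, then $\Gamma_c(u')|_I$ is a left extension of $\Gamma_c(u)|_I$. Otherwise the two words are equivalent.
\end{proposition}
\begin{proof}
We form a skew tableau $T$ from $P(u)$. For a deletion, remove the top left entry. For a prepended letter, shift $P(u)$ one column to the right and put the letter in the first column, below row $c$ and below all nonempty rows. By (T2), the row word of $T$ is equivalent to $u'$, so jeu de taquin turns $T$ into $P(u')$.

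Letters never move down in this process. By (T1), the number of moves that lift a letter from row $c+1$ to row $c$ is $G_c(u')-G_c(u)+1$ for a deletion and $G_c(u')-G_c(u)$ for a prepended letter. In both cases it is at most one. By (T3), all other moves preserve the equivalence class of the word formed by the first $c$ rows. The exceptional move adds a letter to row $c$, which is increasing and is the leftmost factor of this word. Restricting to $I$ and using (T2) finishes the proof.
\end{proof}

\paragraph{Combining two families.}
A \emph{left family} is a sequence of words $u_0,u_1,\ldots$ in which each step prepends a letter or deletes the smallest letter. A \emph{right family} is a sequence $v_0,v_1,\ldots$ in which each step deletes the largest letter. The mirror of Proposition~\ref{prop:slide} applies to the stacks $\Sigma_c(v_j)$. By that proposition, a step moves at most $k$ letters into or within the stack of $k$ rows. We call these moves, together with the deletion if there is one, the \emph{row changes} of the step.

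Take a left family and a right family with no common letters. The summary of $I$ \emph{at} $(i,j)$ is its summary for the $2k$ rows of $\Gamma_k(u_i)\Sigma_k(v_j)$. The pair $(i,j)$ is \emph{valid} for $I$ if no letter of $I$ is deleted in the first $i$ left steps or the first $j$ right steps.

\begin{proposition}\label{prop:product}
Suppose that the two families have $d$ steps in total and involve $O(n)$ letters, and that their row changes are given. Let the values be partitioned into $m=O(n)$ intervals, called \emph{cells}, such that a letter involved in a row change is the only letter of its cell. Suppose that the summaries of the cells at $(0,0)$ are given. Then, after
\[
O\big(k^3(k^2d+m)\log^3n\big)
\]
preprocessing time, the summary of any union of consecutive cells at any valid pair is returned in $O(k^3\log^2n)$ time.
\end{proposition}

Notice that the bound does not grow with the number of letters whose row never changes, except inside the logarithm. This will be essential in Section~\ref{sec:window}. The proof is in Section~\ref{sec:product}.

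\paragraph{Profiles.}
Let $a$ be a letter of $w$, let $x<a$, and let $t\le k$. By (T1) and (T2), the difference $G_t(w|_{(x,a^+)})-G_t(w|_{(x,a^-)})$ is $1$ if $a$ lies in $\Gamma_t(w|_{(x,\infty)})$, and $0$ otherwise. By~\eqref{eq:monge} it is nondecreasing in $x$, and it is $1$ when no letter of $w$ lies between $x$ and $a$. Let $\xi_t(a)$ be the smallest cut, among $-\infty$ and the $b^+$ with $b\in w$, at which it is $1$. Then for $x\le y$,
\[
G_t(w|_{(x,y)})=\#\{a\in w: a<y,\ \xi_t(a)\le x\}-\#\{a\in w:a<x\}.
\]
The \emph{profile} of $w$ consists of the cuts $\xi_t(a)$ and a dominance counting structure for each $t\le k$. It returns $G_t(w|_{(x,y)})$ in $O(\log n)$ time.

The cuts $\xi_t(a)$ also describe the row changes of the left family that deletes the letters of $w$ in increasing order. The mirrored cuts are found from the profile by binary search in $O(k|w|\log^2n)$ time. They describe the right family that deletes the letters of $w$ in decreasing order.

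\paragraph{Algorithm.}
The profile of a single letter is immediate. Otherwise, split $w=uv$ into halves and compute their profiles recursively. Apply Proposition~\ref{prop:product} to the left family of $u$ and the right family of $v$ just described, with one cell per letter of $w$.

Given $x\le y$, let $i$ count the letters of $u$ below $x$, and let $j$ count the letters of $v$ above $y$. The pair $(i,j)$ is valid for the union of the cells whose letters lie in $(x,y)$. By Equation~\eqref{eq:stacks}, the entry $g_{t,2k}$ of its summary is $G_t(w|_{(x,y)})$ for $t\le k$. So each of the $k|w|$ cuts $\xi_t(a)$ is found by a binary search in $O(k^3\log^3n)$ time.

The work outside the recursive calls is $O(k^5|w|\log^3n)$, and the recursion has depth $O(\log n)$. Since transposition turns substrings into intervals of values, we obtain:

\begin{theorem}\label{thm:range}
The profile of a word $w$ of length $O(n)$ can be computed in $O(k^5|w|\log^4n)$ time. Consequently, a word of length $n$ can be preprocessed deterministically in $O(k^5n\log^4n)$ time so that $G_t$ of any substring, for any $t\le k$, is returned in $O(\log n)$ time.
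\end{theorem}

\subsection{Details of combining two families}\label{sec:product}

Build a balanced binary tree over the cells, and consider a node with interval $I$. Only pairs and steps within the valid range of $I$ are considered. Such pairs are also valid for the children. Write $g_{t,c}(i,j)$ for the entries of the summary of $I$ at $(i,j)$.

Call a step of either family \emph{relevant} if it changes the row of a letter in $I$. Call a left step \emph{essential} if a letter of $I$ enters $\Gamma_k$ in it. Summed over the nodes of one level of the tree, there are at most $kd$ relevant steps and at most $d$ essential ones.

\paragraph{Entries with $c\le k$.}
These entries do not depend on $j$, and they change only in relevant steps. The node stores the summary at $(i,0)$ for $i=0$ and for each relevant left step $i$.

\paragraph{Entries with $c>k$.}
Here
\[
g_{t,c}(i,j)=G_t\big(\Gamma_k(u_i)|_I\ \Sigma_{c-k}(v_j)|_I\big).
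\]
Put $\Delta_{i,t,c}(j)=g_{t,c}(i,j)-g_{t,c}(i-1,j)$. If the step $i$ is not essential, then Proposition~\ref{prop:slide} and (T2) give $\Delta_{i,t,c}(j)=0$.

Suppose that $i$ is essential. Then the first factor undergoes a left extension, so $\Delta_{i,t,c}(j)\in\{0,1\}$. From $j-1$ to $j$, the second factor either stays in its equivalence class or undergoes a right extension. In the first case $\Delta_{i,t,c}(j)=\Delta_{i,t,c}(j-1)$. In the second case Proposition~\ref{prop:exchange} gives $\Delta_{i,t,c}(j)\le\Delta_{i,t,c}(j-1)$. Hence there is a number $J(i,t,c)$ such that $\Delta_{i,t,c}(j)=1$ exactly for $j<J(i,t,c)$, and
\[
g_{t,c}(i,j)=g_{t,c}(0,j)+\#\{\text{essential } i'\le i:\ j<J(i',t,c)\}.
\]
The node stores the summary at $(0,j)$ for each relevant right step $j$. For each $t$ and $c$, it also stores a dominance counting structure on the points $(i',J(i',t,c))$. Its whole summary at any valid pair can then be read in $O(k^2\log n)$ time.

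\paragraph{Construction.}
A leaf either has a constant summary, or holds one letter whose row is read from the row changes. Internal nodes are built from the leaves upward. Before a node is built, we can already evaluate its summary at any valid pair in $O(k^3\log n)$ time, by reading the children's summaries and applying Proposition~\ref{prop:merge}.

Each stored summary needs one evaluation, and each $J(i,t,c)$ needs $O(\log n)$ evaluations in a binary search. So one level needs $O(m+kd+k^2d\log n)$ evaluations, which dominate the cost of the counting structures. Summing over the $O(\log n)$ levels gives the preprocessing bound. A query reads and merges the summaries of $O(\log n)$ nodes. This proves Proposition~\ref{prop:product}.

\section{Sliding windows for $k$ rows}\label{sec:window}

We maintain the row tree of $W$ under sliding window updates. Appending was handled in Section~\ref{sec:append}. For a deletion, we need to know which letters change their rows.

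\begin{definition}
For a word $A$, let $A_r$ be $A$ without its first $r$ letters. The $r$-th \emph{record} of $A$ lists, for each $t\le k$, the letter that lies in $\Gamma_t(A_{r-1})$ but not in $\Gamma_t(A_r)$, if there is one.
\end{definition}

By Proposition~\ref{prop:slide}, this letter is unique, and all letters of $\Gamma_t(A_r)$ lie in $\Gamma_t(A_{r-1})$. The row of a letter is the least $t$ for which it lies in $\Gamma_t$. So the first record of $W$ lets us delete the leftmost letter with $O(k)$ changes to the row tree, in $O(k^4\log n)$ time.

\paragraph{Carrying records forward.}
Appending a single letter may change many records. However, the $r$-th record is not needed for another $r-1$ updates. We therefore bring records up to date in batches, at a cost that is nearly independent of the window size.

\begin{proposition}\label{prop:transport}
Let $AB$ be a word of length $O(n)$. Given the row tree of $A$, the first $p$ records of $A$, and the profile of $B$, the first $p$ records of $AB$ can be computed in $O(k^5(p+|B|)\log^3n)$ time.
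\end{proposition}
\begin{proof}
Apply the given records to obtain the row tree of $A_p$. Then append $B$ to a separate version of this tree. Call a letter \emph{active} if it lies in $B$, occurs in a given record, or is bumped from one of the first $k$ rows while $B$ is appended. There are $O(k(p+|B|))$ active letters.

We claim that every letter in the first $p$ records of $AB$ is active. Let $a$ lie in $\Gamma_t(A_{r-1}B)$ but not in $\Gamma_t(A_rB)$, where $r\le p$. Assume that $a$ is not in $B$ and occurs in no given record. Row insertion moves letters only downward, so $a$ lies in $\Gamma_t(A_{r-1})$. Since it occurs in no given record, it lies in $\Gamma_t(A_p)$. On the other hand, all letters of $\Gamma_t(A_pB)$ lie in $\Gamma_t(A_rB)$, so $a$ is not in $\Gamma_t(A_pB)$. Thus $a$ is bumped while $B$ is appended to $A_p$, which proves the claim.

Consider the left family $A_p,A_{p-1},\ldots,A_0$, whose row changes are given by the records. Consider also the right family that deletes the letters of $B$ in decreasing order, whose row changes come from the profile. As cells, take $(a^-,a^+)$ for each active letter $a$, and the gaps between these intervals. A gap contains no letter of $B$, so its summary is read from the row tree of $A_p$. Apply Proposition~\ref{prop:product} with $d=p+|B|$ and $m=O(kd)$.

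Let $y$ be a cell boundary, and let $j$ count the letters of $B$ above $y$. The pair $(p-r,j)$ is valid for $(-\infty,y)$. By Equation~\eqref{eq:stacks}, one query gives $G_t((A_rB)|_{(-\infty,y)})$ for $t\le k$. By (T1) and (T2), the difference
\[
G_t\big((A_{r-1}B)|_{(-\infty,y)}\big)-G_t\big((A_rB)|_{(-\infty,y)}\big)
\]
is $1$ if the $r$-th record of $AB$ has a letter for $t$ and this letter is below $y$. Otherwise it is $0$. By the claim, a binary search over the active letters finds the letter or shows that there is none.

The $kp$ searches take $O(k^4p\log^3n)$ time. The operations on row trees take $O(k^4d\log n)$ time. Both are dominated by the preprocessing in Proposition~\ref{prop:product}.
\end{proof}

\begin{proposition}\label{prop:scratch}
All records of a word $w$ of length $O(n)$ can be computed in $O(k^5|w|\log^4n)$ time.
\end{proposition}
\begin{proof}
The record of a one-letter word lists that letter for every $t$. Otherwise, split $w=AB$ into halves and compute their records recursively, together with their profiles as in Section~\ref{sec:range}. The last $|B|$ records of $w$ are the records of $B$. The first $|A|$ are given by Proposition~\ref{prop:transport}, after building the row tree of $A$ by appending its letters. Each level of the recursion takes $O(k^5|w|\log^3n)$ time.
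\end{proof}

\paragraph{Algorithm.}
We use the schedule of Section~\ref{sec:schedule}, saving the current version of the row tree whenever a job is launched. For $s=2^\ell$, the job $(\ell,\tau)$ computes the first $\min(4s,|W(\tau)|)$ records of $W(\tau)$. There are two cases:
\begin{itemize}
\item The job has a parent, and $|W(\tau')|\ge8s$. Then the parent has computed the first $8s$ records of $A=W(\tau')$. Since time $\tau'$, a word $B$ with $|B|<4s$ has been appended, and $e<4s$ letters have been deleted. We compute the profile of $B$ by Theorem~\ref{thm:range} and the first $8s$ records of $AB$ by Proposition~\ref{prop:transport}. As $W(\tau)$ is $AB$ without its first $e$ letters, the records numbered $e+1,\ldots,e+4s$ are the required ones.
\item Otherwise $|W(\tau)|<12s$, and we apply Proposition~\ref{prop:scratch} to $W(\tau)$.
\end{itemize}
In both cases the job takes $O(k^5s\log^4n)$ time. The job $(0,\tau)$ is executed at once, so the first record of $W(\tau)$ is ready if the next update is a deletion. The row counts at the root of the row tree give $G_1,\ldots,G_k$ by (T1). This establishes:

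\begin{theorem}\label{thm:window}
For a word $W$ of at most $n$ letters under sliding window updates, the first $k$ rows of $P(W)$ and the values $G_1(W),\ldots,G_k(W)$ can be maintained in $O(k^5\log^5n)$ deterministic worst-case time per update. In particular, the LIS length can be maintained in $O(\log^5n)$ time per update.
\end{theorem}

\section{Conclusion}

We have shown that exact LIS lengths, and any fixed number of Greene invariants, can be maintained over a sliding window in polylogarithmic worst-case time. For the LIS, the same holds with updates at both ends. We have not tried to minimize the powers of $\log n$. Two questions remain: (i) Can $G_2,\ldots,G_k$ also be maintained in polylogarithmic time under updates at both ends? Section~\ref{sec:window} relies on knowing which letters will leave next, while Section~\ref{sec:deque} relies on there being a single crossing value. (ii) Can the dependence on $k$ in Theorems~\ref{thm:range} and~\ref{thm:window} be made linear, as it is for ordinary row insertion?

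\end{document}
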